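\documentclass[twoside,a4paper,reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[top=30mm,right=30mm,bottom=30mm,left=30mm]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PO}{\mathrm{P}\Omega}
\newcommand{\FF}{\mathcal F}
\newcommand{\RR}{\mathcal R}
\newcommand{\UU}{\mathcal U}
\newcommand{\EE}{\mathcal E}
\newcommand{\AAA}{\mathcal A}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathcal M}
\newcommand{\tQ}{\tilde Q}

\newtheorem{theorem}{Theorem}
\newtheorem{coroll}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\title[Prescribed finite simple images]{Finitely presented groups with prescribed finite simple images}
\author{Claude}
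\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F10; Secondary 20D06, 20E18, 20F05}

\begin{abstract}
We study which sets of finite simple groups occur as the set of all finite simple images of a finitely presented group. The alternating and classical images can always be recognised in nondeterministic time polynomial in the degree or dimension $d$ and in the logarithm of the field size $q$. We prove a converse in large rank: if both $\log q$ and the recognition time are bounded by a certain small power of $d$, then a set of alternating and classical groups is exactly the set of simple images of some finitely presented group. For example, there is a finitely presented group whose finite simple images are the alternating groups and nothing else. Up to a polynomial change of scale, the sets of degrees of alternating images are precisely the spectra of first-order sentences.
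\end{abstract}

\maketitle

\section{Introduction}

Bridson and Wilton \cite{BW} showed that the existence of a finite simple image cannot be decided from a finite presentation. Later work of Bridson, Evans, Liebeck and Segal \cite{BELS} shows that the rank of the simple groups is decisive. For a fixed untwisted Lie type, one can decide whether there are infinitely many images of that type, and list them when there are not. For a collection of alternating groups of unbounded degree, or classical groups of unbounded dimension, one can decide neither whether there is an image in the collection nor whether there are infinitely many.

Behind these results lies a structural question: which sets of finite simple groups occur as the set of \emph{all} simple images of a finitely presented group? For finitely generated groups, anything can happen in large rank. Following constructions of Segal \cite{Se} and Pyber \cite{Py}, Kassabov and Nikolov \cite{KN} proved that every topologically finitely generated Cartesian product of finite simple groups with ranks tending to infinity is the profinite completion of a finitely generated group. There are only countably many finite presentations, so this cannot carry over unchanged. Indeed we have not found in the literature even a finitely presented group with infinitely many finite simple images, all of them alternating. We show here that in large rank the obstacle is essentially one of computational complexity.

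The \emph{name} of an alternating or classical simple group consists of its series (see Table \ref{kinds}), its degree or dimension $d$, and its field size $q$, with the numbers written in binary. For alternating groups we put $q=1$. A set of such groups is \emph{recognisable in time} $f(d,q)$ if some nondeterministic Turing machine accepts exactly the names of its members, each by a computation of length $O(f(d,q))$. We begin with an easy restriction.

\begin{theorem}\label{upper}
The set of alternating and classical simple images of a finitely presented group is recognisable in time polynomial in $d$ and $\log q$.
\end{theorem}

Our main result is a converse.

\begin{theorem}\label{main}
There is an absolute constant $\epsilon>0$ with the following property. Let $\FF$ be a set of alternating and classical simple groups such that
\begin{itemize}
\item[(a)] $\log q=O(d^{\epsilon})$ for the groups in $\FF$, and
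\item[(b)] $\FF$ is recognisable in time $d^{\epsilon}$.
\end{itemize}
Then there is a finitely presented group $G$ whose finite simple images are precisely the groups in $\FF$. Moreover, every finite image of $G$ is a central product of quasisimple groups.
\end{theorem}

Condition (b) is mild, since $d^\epsilon$ is exponential in the number of digits of $d$. For example, if $\NN$ is any set of integers $n\ge5$ that lies in NP, then $\{A_n:n\in\NN\}$ is the set of simple images of a finitely presented group. So are the set of all alternating and classical simple groups with $q\le d$, and the set of groups $\PSL_p(p)$ with $p\geq 5$ prime.

\medskip
\noindent{\bf Remarks }
1. Some condition forcing the rank to grow is needed. By \cite[Theorem 4]{BELS}, a finitely generated group with infinitely many images $\PSU_3(q)$ also has infinitely many images $\PSL_3(q)$.

\noindent 2. The exponents in Theorems \ref{upper} and \ref{main} do not match, and we have made no attempt to optimise $\epsilon$. We do not claim that $G$ is residually finite.

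\medskip
The difference between the exponents disappears after a polynomial change of scale. Recall that NE is the class of sets of integers $n$ that can be recognised in nondeterministic time $n^{O(1)}$. By a theorem of Jones and Selman \cite{JS}, these are the \emph{spectra}, that is, the sets of sizes of the finite models of first-order sentences.

\begin{coroll}\label{spec}
Let $S_n$ $(n\ge5)$ be one of the series $A_n$, $\PSL_n(q)$, $\PSU_n(q)$, $\PSp_{2n}(q)$, $\PO_{2n+1}(q)$, $\PO^{\pm}_{2n}(q)$, with $q$ fixed. For a set $\NN$ of integers $n\ge5$, the following are equivalent:
\begin{itemize}
\item[(i)] $\NN$ lies in {\rm NE};
\item[(ii)] for some $k\ge1$ there is a finitely presented group that maps onto $S_{n^k}$ exactly when $n\in\NN$;
\item[(iii)] for some $k\ge1$ there is a finitely presented group whose finite simple images are precisely the groups $S_{n^k}$ with $n\in\NN$.
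\end{itemize}
\end{coroll}

For the fields that occur there is an exact answer with no change of scale.

\begin{coroll}\label{fields}
A set of prime powers is recursively enumerable if and only if it has the form
$\{q: G \hbox{ maps onto } \PSL_d(q)\hbox{ for some }d\}$ for a finitely presented group $G$.
\end{coroll}

We can also determine how hard the problems of \cite{BELS} are for alternating groups. Part (ii) below shows that the undecidability persists even with an oracle for the halting problem.

\begin{coroll}\label{hard}
{\rm (i)} There is a finitely presented group $G$ for which the problem of deciding, given $n$ in binary, whether $G$ maps onto $A_n$ is {\rm NEXP}-complete.

{\rm (ii)} The set of finite presentations of groups with infinitely many alternating images is $\Pi^0_2$-complete. The same holds with `finite simple' in place of `alternating'.
\end{coroll}

The main ingredient in the proof of Theorem \ref{main} is Theorem \ref{ingr}. It turns a finite set of local rules for labelling a torus into a finitely presented group whose simple images are read off from the permitted labellings. Several earlier ideas enter. The use of a large alternating subgroup to reduce a Curtis--Tits presentation to boundedly many relations is due to Guralnick, Kantor, Kassabov and Lubotzky \cite{GKKL}. Spreading commutator relations by conjugation goes back to Baumslag \cite{Ba}, and our use of spare coordinates resembles that of Krsti\'c and McCool \cite{KM} for Steinberg groups. Machines were encoded in finite quotients by Slobodskoi \cite{Sl}.

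Our permutation groups are finite relatives of Nekrashevych's alternating full groups \cite{Ne}, and two recent preprints use devices close to ours for other purposes. In \cite{OAI} an infinite simple full group is presented by means of permutations of finitely many tracks, translations of the tracks, and relations propagated along inclined lines. In \cite{FYZZ} periodic tilings are encoded by commuting idempotents in finite algebras.

\section{Proof of Theorem \ref{upper}}

Let $G$ have a finite presentation with generators $x_1,\dots,x_k$, and let the name of $S$ be given. In nondeterministic polynomial time we can construct generators for $S$. We use $3$-cycles if $S$ is alternating. If $S$ is classical we use root elements, with parameters running over a basis over the prime field, and compute with matrices modulo scalars.

By \cite{BS}, every element of $S$ can be computed from any generating set by a straight-line program of length at most $(1+\log_2|S|)^2$. Guess programs computing elements $g_1,\dots,g_k$ of $S$, and check that these satisfy the relations of $G$. Then guess programs recovering the original generators from the $g_i$. Some sequence of guesses succeeds if and only if $S$ is an image of $G$. \qed

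\section{Proof of Theorem \ref{main}}

We set up notation in Section \ref{nota} and state Theorem \ref{ingr} in Section \ref{syst}, postponing its proof to Section \ref{proofingr}. Theorem \ref{main} is deduced from it in Sections \ref{mach} and \ref{deduc}. Groups act on the right throughout.

\subsection{The simple groups}\label{nota}

A \emph{coloured set} is a finite set $\Sigma=\Sigma_0\sqcup\Sigma_1$, and subsets inherit the colouring. A \emph{kind} is a row of Table \ref{kinds}, together with a value of $q$ in the classical rows.

\begin{table}[ht]
\caption{The kinds}\label{kinds}
\[
\begin{array}{|l|l|}
\hline
\hbox{series} & \hbox{the spaces }V_0,V_1\\
\hline
A_N & \hbox{none}\\
\PSL_N(q) & \hbox{lines with the zero form}\\
\PSU_N(q) & \hbox{non-degenerate hermitian lines}\\
\PSp_{2N}(q) & \hbox{symplectic planes}\\
\PO_N(q),\ Nq\hbox{ odd} & \hbox{lines with the quadratic form }x^2\\
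\PO^+_{2N}(q) & \hbox{hyperbolic planes}\\
\PO^-_{2N}(q) & V_0\hbox{ a hyperbolic plane, }V_1\hbox{ an anisotropic plane}\\
\hline
\end{array}
\]
\end{table}

Fix a kind. In the alternating case put $Q(\Sigma)=\Alt(\Sigma)$. Otherwise let $V_\Sigma$ be the orthogonal direct sum of one copy of $V_j$ for each point of $\Sigma_j$ $(j=0,1)$, and let $Q(\Sigma)$ be the derived group of its isometry group. For $|\Sigma|\ge9$ this group is quasisimple. Write $S(\Sigma)$ for its simple quotient and $\tQ(\Sigma)$ for its universal cover, which is $2.\Alt(\Sigma)$ or the simply connected classical group \cite[\S6.1]{GLS}. If $\Sigma\subseteq\Omega$ then $\tQ(\Sigma)\le\tQ(\Omega)$ in the natural way. If $|\Sigma|=N$ and $|\Sigma_1|$ is odd, then $S(\Sigma)$ is the group in the table. (The colours are needed only for the last row.)

When $\Sigma$ has at least five points of each colour, put
\[
A(\Sigma)=2.\Alt(\Sigma_0)\times2.\Alt(\Sigma_1).
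\]
Permuting points or summands gives a homomorphism $A(\Sigma)\to Q(\Sigma)$, and so an action of $A(\Sigma)$ on $\tQ(\Sigma)$. A $3$-\emph{cycle} in $2.\Alt(\Sigma)$ means the unique lift of order $3$ of a $3$-cycle.

By results of Liebeck and Shalev \cite{LS} and Tamburini and Wilson \cite{TW} (see \cite[Theorem 2.1]{BELS}), every alternating or classical simple group of large enough degree or dimension is generated by two copies of $A_5$. Fix $r\ge100$ such that this holds whenever $d\ge 2r$. Fix coloured sets
\[
J\subset I\subset F
\]
with respectively $r$, $3r$ and $m=6r+1$ points of each colour. Let $F^+=F\cup\{*\}$, where $*$ has colour $0$. Define
\[
L=\SL_2(5)*\SL_2(5),\qquad B=A(I)*L,
\]
and let $\AAA$ be the set of non-identity elements in the three finite free factors of $B$.

For each kind there is an epimorphism $\eta:L\to Q(J)$. It induces a homomorphism $B\to Q(I)$, which is onto because the $A(I)$-conjugates of $Q(J)$ generate $Q(I)$ (see the proof of Lemma \ref{local}). A list of words over $\AAA$ is \emph{valid} for the kind if, for some epimorphism $\eta$, it normally generates the kernel of $B\to S(I)$.

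\subsection{Systems}\label{syst}

\noindent{\bf Definition }
A \emph{system} consists of
\begin{itemize}
\item[(i)] a finite directed graph with edge set $\Lambda$, and a set $\Lambda_0\subseteq\Lambda$ of \emph{initial} edges;
\item[(ii)] sets of triples $\UU\subseteq\RR\subseteq\Lambda^3$;
\item[(iii)] a labelling $\ell:\Lambda\to\AAA\cup\{\#\}$ taking the value $\#$ on $\Lambda_0$.
\end{itemize}
A \emph{solution} is a closed walk $\sigma:\Z/n\to\Lambda$ of odd length $n$ such that $\sigma(x)$ is initial exactly when $x=0$, and
\[
(\sigma(x),\sigma(y),\sigma(x+y))\in\RR\quad\hbox{for all }x,y.
\]

Given a solution, put $X=(\Z/n)^2$, and call the displayed triple the \emph{pattern} at $(x,y)\in X$. Let $U$ be the set of points whose pattern lies in $\UU$, and define
\[
\Omega_\sigma=(X\times F)\sqcup(U\times\{*\}),
\]
coloured by the second coordinate. This set has $2mn^2+|U|$ points, of which an odd number have colour $1$. The \emph{relators} of $\sigma$ are the words into which the symbols $\#$ cut $\ell(\sigma(0))\cdots\ell(\sigma(n-1))$.

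\begin{thm}\label{ingr}
Suppose that each solution $\sigma$ of a system is assigned a kind for which its relators are valid. Then there is a finitely presented group $G$ whose finite simple images are precisely the groups $S(\Omega_\sigma)$, and whose finite images are all central products of quasisimple groups. A presentation of $G$ can be computed from the system.
\end{thm}

\subsection{Turing machines}\label{mach}

We need two quoted results.
\begin{itemize}
\item By \cite{BGKLP}, a presentation of a simple group $S$ of Lie type, other than a twisted group of rank one, can be computed in time polynomial in $\log|S|$ from its name and a description of the field with a primitive root. (Exponents written in binary can be removed by adding generators for repeated squares.)
\item By \cite{BGT,PS}, if $S$ is a simple group of Lie type of bounded rank, then every connected Cayley graph of $S$ has diameter $(\log|S|)^{O(1)}$.
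\end{itemize}

\begin{lemma}\label{short}
There is a nondeterministic Turing machine which, given a kind and a list of words over $\AAA$, accepts only if the list is valid for that kind. For each kind it accepts some list in time polynomial in $\log q$.
\end{lemma}

\begin{proof}
For the alternating kind we use one fixed valid list. For a classical kind, note that $V_I$ has bounded dimension. Guess the field, a primitive root with a certificate, and the forms on $V_0$ and $V_1$. Guess isometries of $V_J$ satisfying the relations of $L$. As $L$ is perfect, they define a homomorphism $\eta:L\to Q(J)$.

Compute presentations of $S(J)$ and $S(I)$. Guess words in the generators of $L$ whose images are not all scalar and satisfy the relations of $S(J)$ modulo scalars. This certifies that $\eta$ is onto.

Let $\langle Z\mid\mathcal S\rangle$ be the presentation of $S(I)$. Guess a word $w_z$ over $\AAA$ for each $z\in Z$, and a word $w'_a$ over $Z^{\pm1}$ for each $a\in\AAA$. Check that the given list is obtained from the words in $\mathcal S$ and the words $a^{-1}w'_a$ by substituting $w_z$ for $z$, and that every word of the list acts as a scalar on $V_I$. The quotient of $B$ by the list is then an image of $S(I)$, and it also maps onto $S(I)$. So the list is valid. By the diameter bound, all the guessed words can be chosen of length polynomial in $\log q$.
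\end{proof}

Let $\MM$ be a one-tape nondeterministic Turing machine whose input, written on six tracks, consists of five integers in binary and a word $R$ over $\AAA\cup\{\#\}$. Call $(w,k_0,k_1,k_2,k_3,R)$ \emph{admissible} if $w\ge3$ is odd, $0\le k_j<w$, the word $R$ begins with $\#$ and has length less than $w$, and $\MM$ accepts $(w-1,k_0,\dots,k_3,R)$ in fewer than $w$ steps.

\begin{lemma}\label{tiles}
From $\MM$ one can construct a system in which every solution determines an admissible tuple, and every admissible tuple arises. For corresponding solutions and tuples we have
\[
n=w^2,\qquad |U|=k_0+k_1w+k_2w^2+k_3w^3,
\]
and the relators are the words into which $\#$ cuts $R$.
\end{lemma}

\begin{proof}
Identify $\Z/n$ with $\{0,\dots,n-1\}$, and let the edges carry finitely many tracks of symbols. By recording also the transitions of a finite automaton, we can impose any regular condition on the word $\sigma(0)\cdots\sigma(n-1)$. In particular we can require exactly one position $w$ to be marked, with $1<w<n$, and let each position record whether it precedes $w$. By restricting the triples in $\RR$ whose middle entry is marked, we can then impose any condition on the pairs $(\sigma(x),\sigma(x+w))$.

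Introduce a flag that is on at $0$, is off at $1,\dots,w-1$, and takes the same value at $x$ and $x+w$. This forces $w$ to divide $n$, and the flag to mark the multiples of $w$. Regard the position $iw+j$ as the cell in row $i$ and column $j$ of a rectangle. The boundary of this rectangle can be recognised locally, and we can impose any conditions on horizontally or vertically adjacent cells. The usual constructions with Wang tiles (see \cite{Ro}) therefore apply, and we use them to obtain the following features.
\begin{itemize}
\item[(1)] A diagonal joins two opposite corners, so that $n=w^2$.
\item[(2)] A binary counter displays the number $i$ in row $i$.
\item[(3)] Two cells $k_1w+k_0$ and $k_3w+k_2$ are marked. The rows containing them are marked, as are the rows in which their columns meet the diagonal.
\item[(4)] The counter values in the last row and in these four rows are copied along the columns to row $0$. That row also carries a word $R$, beginning with $\#$ and followed by blanks.
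\item[(5)] The successive rows display an accepting computation of $\MM$ on this input.
\end{itemize}
The label of a position is its letter of $R$ if it has one, and is $\#$ otherwise. Finally, let each position record whether it comes before, at or after each cell marked in (3). Choose $\UU$ so that $(x,y)\in U$ exactly when $y<k_3w+k_2$, or $y=k_3w+k_2$ and $x<k_1w+k_0$. This gives the stated value of $|U|$.
\end{proof}

\subsection{Deduction of Theorem \ref{main}}\label{deduc}

Let $\MM$ behave as follows on the input $(w-1,k_0,\dots,k_3,R)$. It computes
\[
N=2mw^4+k_0+k_1w+k_2w^2+k_3w^3
\]
and guesses a kind. It verifies by (b) that the group of this kind with parameter $N$ in Table \ref{kinds} belongs to $\FF$, and by Lemma \ref{short} that $R$ encodes a valid list for this kind. Apply Lemma \ref{tiles}, and assign to each solution the kind guessed in its computation. Theorem \ref{ingr} gives a finitely presented group $G$ whose simple images all belong to $\FF$.

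Conversely, take a group in $\FF$ with parameter $N$. If $N$ is large there is an odd $w$ with $2mw^4\le N<(2m+1)w^4$, and so $N$ has the displayed form with $0\le k_j<w$. Simulation on one tape costs a fixed power of the running time. Hence, by (a), (b) and Lemma \ref{short}, $\MM$ accepts a suitable input in time $O(N^{C\epsilon})$, where $C$ is an absolute constant. Choose $\epsilon<1/(4C)$. For large $N$ this time is less than $w$, and so our group is an image of $G$.

By (a), only finitely many members of $\FF$ are missed. The direct product of $G$ with these groups has the required properties. \qed

\section{Proof of Theorem \ref{ingr}}\label{proofingr}

The group $Q(\Omega_\sigma)$ is generated by one copy of $Q(F)$ above each point of $X$, together with some permutations. Our presentation will mention only the diagonal products of these copies over the points with a given pattern. The work lies in recovering the individual copies inside an arbitrary finite image, and then reassembling $Q(\Omega_\sigma)$ from them.

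Call a perfect group \emph{centrally closed} if all its central extensions split. We use the following standard facts without comment.
\begin{itemize}
\item If $M$ is perfect, then $M/Z(M)$ has trivial centre.
\item Perfect subgroups that commute modulo the centre commute.
\item Two homomorphisms from a perfect group that agree modulo the centre are equal.
\item A homomorphism from a centrally closed group to $M/Z(M)$ lifts to $M$.
\end{itemize}

\subsection{Local presentations}

Carmichael's presentation of the alternating group \cite[\S6.3]{CM} gives, for distinct $a,b\in\Omega$,
\begin{equation}\label{carm}
2.\Alt(\Omega)=\langle z,\,c_\omega\ (\omega\ne a,b)\mid z^2=[z,c_\omega]=c_\omega^3=1,\ (c_\omega c_{\omega'})^2=z\ (\omega\ne\omega')\rangle,
\end{equation}
where $c_\omega=(\omega\,a\,b)$. In the next two lemmas a kind is fixed, and $\Omega$ is a coloured set with at least $3r$ points of each colour. A subset is \emph{small} if it has exactly $r$ points of each colour.

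\begin{lemma}\label{local}
Let $\phi_\Sigma:\tQ(\Sigma)\to W$ be homomorphisms, one for each small $\Sigma\subset\Omega$, any two of which agree on the intersection of their domains. Then they extend to a homomorphism $\tQ(\Omega)\to W$.
\end{lemma}

\begin{proof}
We shall find a presentation of $\tQ(\Omega)$ with two properties:
\begin{itemize}
\item[(1)] the generators occurring in any one relation lie in $\tQ(\Sigma)$ for some small $\Sigma$;
\item[(2)] if $|\Delta|=14$, then for some small $\Sigma$ the group $\tQ(\Delta)$ lies in the subgroup generated by those generators that belong to $\tQ(\Sigma)$.
\end{itemize}
By (1), the values of the $\phi_\Sigma$ on the generators define a homomorphism on $\tQ(\Omega)$. By (2), it has the required values on each $\tQ(\Delta)$. This suffices, since we shall also see that $\tQ(\Sigma)$ is generated by its subgroups $\tQ(\Delta)$ with $|\Delta|=14$.

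In the alternating case all this follows from (\ref{carm}). In a classical case, divide $\Omega$ into blocks of four points of the same colour and a remainder of at most six points. When the form is non-zero, the space of each block is a sum of hyperbolic planes. Choose a standard basis of $V_\Omega$ as a union of such bases for the blocks and the remainder. Each root subgroup $X_\alpha$ is then supported on at most two blocks and the remainder, and so on at most $14$ points. The same construction applied to $\Sigma$ gives the assertion about generation.

By the Curtis--Tits theorem \cite[Theorem 2.9.3]{GLS}, $\tQ(\Omega)$ is the universal completion of the amalgam of the groups $\langle X_{\pm\alpha},X_{\pm\alpha'}\rangle$ with $\alpha,\alpha'$ fundamental. Hence it is presented by all its root elements, subject to the relations among them that hold inside the groups $\langle X_{\pm\alpha},X_{\pm\alpha'}\rangle$ with $\alpha,\alpha'$ arbitrary. Indeed, these relations express every root subgroup as a conjugate of a fundamental one by a product of fundamental reflections.

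Each relation is supported on at most $22$ points, which gives (1). For (2), let $\Delta'$ be the union of the remainder and the blocks meeting $\Delta$. Then $|\Delta'|\le62$, and $\tQ(\Delta')$ is generated by the root subgroups that it contains.
\end{proof}

The next lemma is a form of the method of \cite{GKKL}.

\begin{lemma}\label{spread}
Suppose $J\subset I\subseteq\Omega$. Let $\beta:A(\Omega)\to W$ and $\psi:\tQ(I)\to W$ be homomorphisms such that
\begin{itemize}
\item[(i)] $\psi(g)^{\beta(\pi)}=\psi(g^\pi)$ for $g\in\tQ(I)$ and $\pi\in A(I)$;
\item[(ii)] $\beta(A(\Omega\setminus J))$ centralises $\psi(\tQ(J))$.
\end{itemize}
Then $\psi$ extends to a homomorphism on $\tQ(\Omega)$ whose image is generated by the conjugates of $\psi(\tQ(J))$ under $\beta(A(\Omega))$.
\end{lemma}

\begin{proof}
Every small set is $J\pi$ for some $\pi\in A(\Omega)$. Define $\phi_{J\pi}(g^\pi)=\psi(g)^{\beta(\pi)}$ for $g\in\tQ(J)$. The stabiliser of $J$ in $A(\Omega)$ is generated by $A(\Omega\setminus J)$ and elements of $A(I)$, so this is well defined by (i) and (ii). For $\Sigma\subset I$ the map $\phi_\Sigma$ is the restriction of $\psi$. Any two small sets can be moved into $I$ by one element of $A(\Omega)$, so the corresponding maps agree on the intersection of their domains. Now apply Lemma \ref{local}.
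\end{proof}

If a set is partitioned into classes, call a subset or a $3$-cycle \emph{transversal} if its points lie in different classes.

\begin{lemma}\label{cycles}
Let $\Omega$ be a finite set partitioned into at least nine non-empty classes. Suppose that an element $\hat c\in W$ is given for each transversal $3$-cycle $c$, and that
\begin{itemize}
\item[(a)] for each transversal $\Sigma$ with $5\le|\Sigma|\le9$, the map $c\mapsto\hat c$ on the $3$-cycles in $\Sigma$ extends to a homomorphism on $2.\Alt(\Sigma)$;
\item[(b)] $\hat c$ and $\hat c'$ commute whenever $c$ and $c'$ are disjoint.
\end{itemize}
Then $c\mapsto\hat c$ extends to a homomorphism $2.\Alt(\Omega)\to W$.
\end{lemma}

\begin{proof}
Start with a transversal set $\Delta$ of size $9$, and add one point at a time. Suppose that an extension $\beta$ is defined on $2.\Alt(\Omega')$, where $\Delta\subseteq\Omega'$, and let $\omega\notin\Omega'$. Choose eight points of $\Delta$ that form with $\omega$ a transversal set $\Sigma$, and let $a,b$ be two of them.

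In the presentation (\ref{carm}) for $\Omega'\cup\{\omega\}$, send $c_\omega$ to $\hat c_\omega$, and send the other generators to their images under $\beta$. By (a), the relations involving only points of $\Sigma$ hold. The transversal $3$-cycles in $\Omega'\setminus\{a,b\}$ generate a transitive group on that set, and their images centralise $\hat c_\omega$ by (b). Conjugating by them gives the remaining relations. Thus $\beta$ extends, with the right values on the $3$-cycles in $\Sigma$.

Given a transversal $3$-cycle $(\omega\,\xi\,\xi')$, choose $a',b'\in\Sigma$ so that $\{\omega,\xi,\xi',a',b'\}$ is a transversal set of size $5$. The extension has the right values on $(\omega\,a'\,b')$, $(\xi\,a'\,b')$ and $(\xi'\,a'\,b')$. By (a) it therefore has the right value on $(\omega\,\xi\,\xi')$.
\end{proof}

\subsection{Splittings}\label{split}

Fix $\pi_0\in A(F)$ with $I\pi_0\cap I=\emptyset$, and define the finitely presented group
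\[
K=\big\langle A(F),\,L\ \big|\ [L,A(F\setminus J)]=1,\ [L,L^{\pi_0}]=1\big\rangle.
\]
There is a natural homomorphism $B\to K$, which we omit from the notation. The groups $A(F)$ and $L$ are centrally closed, and the relations say that certain perfect subgroups commute. So $K$ is centrally closed.

If $D\subseteq F$ has at least five points of each colour, then $A(D)$ has normal closure $K$, because $L$ becomes abelian modulo $A(F)$. In particular $P_1=A(J)$ and $P_2=A(J\pi_0)$ are commuting perfect subgroups, each with normal closure $K$.

Let $\iota:K\to W$ be a homomorphism. A \emph{splitting} of $\iota$ is a finite family of homomorphisms $K\to W$ with commuting images and with product $\iota$. The product of a subfamily is a \emph{part} of $\iota$. A set of parts is \emph{compatible} if its members all arise in this way from one splitting.

For compatible parts we have the Boolean operations $\wedge$, $\vee$ and $e\mapsto\bar e$, with least element the trivial homomorphism $0$. They do not depend on the splitting, since $K$ is perfect and
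\begin{equation}\label{meet}
\bar e(k)=e(k)^{-1}\iota(k),\qquad (e\wedge f)([k,k'])=[e(k),f(k')].
\end{equation}
An element $g$ that centralises $\iota(K)$ acts on parts by $e^g(k)=e(k)^g$, and this action preserves the operations.

\begin{lemma}\label{bool}
A finite set $\EE$ of pairwise compatible parts is compatible.
\end{lemma}

\begin{proof}
We may assume that $\EE$ is non-empty and closed under complements. Let $M$ be the perfect group generated by the subgroups $e(K)$ with $e\in\EE$, and put
\[
M_e=\langle(e\wedge f)(K):f\in\EE\rangle.
\]
Then $M$ is generated by $M_e$ and $M_{\bar e}$. We claim that these two subgroups commute.

For any $f,f'\in\EE$, the groups $f(P_1)$ and $f'(P_2)$ commute, by compatibility. Hence, by (\ref{meet}), $(e\wedge f)(P_1)$ commutes with $(\bar e\wedge f')(P_2)$. Conjugating by $e(k)\bar e(k')$ shows that $(e\wedge f)(P_1^k)$ commutes with $(\bar e\wedge f')(P_2^{k'})$ for all $k,k'\in K$. The claim follows.

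Thus each $e$ gives a direct decomposition of $M/Z(M)$. This group has trivial centre, so these decompositions have a common refinement $M/Z(M)=\prod_\alpha M_\alpha$. Project $\iota$ to $M_\alpha$ and lift the result to a homomorphism $\kappa_\alpha:K\to M$. The images of the $\kappa_\alpha$ commute. Each $e\in\EE$ agrees modulo $Z(M)$ with the product of those $\kappa_\alpha$ for which $M_\alpha$ lies in the image of $M_e$, and so it equals that product. Applying this to $e$ and $\bar e$ shows that $\prod\kappa_\alpha=\iota$.
\end{proof}

In particular, a part that is compatible with every member of a finite compatible set is compatible with all their Boolean combinations. We use this repeatedly.

\subsection{The presentation}

We may arrange that the system has two further properties, without changing its solutions in any essential way.
\begin{itemize}
\item[(N1)] The vertices are divided into even and odd ones, and every non-initial edge joins vertices of opposite parity.
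\item[(N2)] If one of the first two entries of a triple in $\RR$ is initial, then the other two entries are equal.
\end{itemize}
For (N1), take an even and an odd copy of each vertex. Lift each non-initial edge to two edges that change parity, and each initial edge to one edge between even vertices. Solutions lift uniquely, since they have odd length. For (N2), delete the offending triples, which cannot occur in a solution.

Define
\[
H=\langle s,t,\delta,\rho\mid[s,t]=\rho^4=1,\ s^\delta=s^2,\ s^\rho=t,\ t^\rho=s^{-1},\ \delta^\rho=\delta^{-1}\rangle.
\]
This group has finite abelianisation. In any finite image of $H$, the subgroup $\langle s,t\rangle$ is abelian, normal and of odd order, and is inverted by $\rho^2$.

For odd $n$, let $s,t,\delta,\rho$ act on $(\Z/n)^2$ by sending $(x,y)$ to
\[
(x+1,y),\quad(x,y+1),\quad(2x,y/2),\quad(-y,x)
\]
respectively. These permutations are even. Indeed $s$ and $t$ have odd order, $\delta$ is a quotient of two conjugate permutations, and $\rho$ is a product of $(n^2-1)/4$ cycles of length $4$.

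Our group $\Gamma$ will be a quotient of the free product of four groups:
\begin{itemize}
\item the direct power $K^{\RR}$, with coordinate maps $\theta_\xi:K\to\Gamma$ $(\xi\in\RR)$;
\item the direct power $H^F=\prod_{i\in F}H_i$, where $h_i$ denotes the copy of $h\in H$ in $H_i$;
\item $A(F^+)$, with map $\nu:A(F^+)\to\Gamma$;
\item $B$, with map $v:B\to\Gamma$.
\end{itemize}
An element $h$ of $H$ written without a subscript stands for $\prod_{i\in F}h_i$.

Put $\iota=\prod_{\xi\in\RR}\theta_\xi$ and $\theta_\UU=\prod_{\xi\in\UU}\theta_\xi$. For $\Lambda'\subseteq\Lambda$ and $j=1,2,3$, let $e_j(\Lambda')$ be the product of those $\theta_\xi$ for which the $j$th entry of $\xi$ lies in $\Lambda'$. Set
\[
f_j=e_j(\Lambda_0),\qquad p=f_1\wedge f_2,\qquad e_\#=e_1(\ell^{-1}(\#)),\qquad
\gamma=\prod_{\xi\in\RR}\theta_\xi(\ell(\xi_1)),
\]
where in the last product $\#$ is read as $1$.

We assign \emph{supports} in $F^+$ as follows. The groups $H_i$, $\theta_\xi(L)$ and $v(B)$ have supports $\{i\}$, $J$ and $I$ respectively. For a $3$-cycle $c$, the elements $\theta_\xi(c)$ and $\nu(c)$ have the same support as $c$. The relations of $\Gamma$ are these.
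\begin{itemize}
\item[(R1)] Any two of these groups or elements with disjoint supports commute.
\item[(R2)] For $\pi\in A(F)$ we have $h_i^{\iota(\pi)}=h_{i\pi}$ and $\nu(\pi)=\theta_\UU(\pi)$.
\item[(R3)] The elements $t$, $s$, $st^{-1}$ centralise the images of $e_1(\Lambda')$, $e_2(\Lambda')$, $e_3(\Lambda')$ respectively.
\item[(R4)] If $\Lambda^+$ and $\Lambda^-$ are the sets of edges ending and starting at a given vertex, then $e_1(\Lambda^+)^s=e_1(\Lambda^-)$ and $e_2(\Lambda^+)^t=e_2(\Lambda^-)$.
\item[(R5)] Each $\delta_i$ and $\rho_i$ centralises $p(K)$.
\item[(R6)] For $b\in B$, the element $v(b)$ commutes with $s\gamma$, and $v(b)\iota(b)^{-1}$ centralises $e_\#(K)$.
\item[(R7)] $v(B)$ commutes with $v(B)^{\iota(\pi_0)}$.
\end{itemize}
It suffices to impose these relations on generators, so $\Gamma$ is finitely presented. Since $K$, $A(F^+)$ and $B$ are perfect, the derived group $G=\Gamma'$ has finite index. Hence $G$ is finitely presented, and a presentation can be computed by the Reidemeister--Schreier method.

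\begin{lemma}\label{onto}
For each solution $\sigma$, the group $G$ maps onto $S(\Omega_\sigma)$.
\end{lemma}

\begin{proof}
Let $\eta:L\to Q(J)$ witness the validity of the relators. It extends to a homomorphism $K\to Q(F)$, and so gives homomorphisms $\kappa_\alpha:K\to Q(\{\alpha\}\times F)$ for $\alpha\in X$. Send $\theta_\xi$ to the product of the $\kappa_\alpha$ over the points $\alpha$ with pattern $\xi$. Let $H_i$ permute $X\times\{i\}$ as above, and let $A(F^+)$ permute $U\times F^+$ through the second coordinate.

For $\alpha=(x,y)$, let $u(\alpha)\in B$ be the product of the labels that follow the last $\#$ in $\ell(\sigma(0))\cdots\ell(\sigma(x))$. Send $v(b)$ to $\prod_\alpha\kappa_\alpha(b^{u(\alpha)})$.

Relations (R1)--(R4) and (R7) are immediate. So is (R5), because $p$ maps to $\kappa_o$, where $o=(0,0)$ is fixed by $\delta$ and $\rho$. The component of $v(b)^{s\gamma}$ at $\alpha s$ is given by $b^{u(\alpha)\ell(\sigma(x+1))}$. If $\ell(\sigma(x+1))\ne\#$, this equals $b^{u(\alpha s)}$. Otherwise $u(\alpha)$ is a relator and $u(\alpha s)=1$, and the two components agree because relators map to the centre of $Q(I)$. This gives the first half of (R6), and the second is clear.

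We thus have a homomorphism $\Gamma\to Q(\Omega_\sigma)$. Conjugating the $3$-cycles of $\kappa_o(K)$ by $H^F$ and $\nu(A(F^+))$ shows that its image contains the image of $A(\Omega_\sigma)$. It also contains $Q(\{o\}\times J)$, and hence every $Q(\Sigma)$ with $\Sigma$ small. So the homomorphism is onto. As $Q(\Omega_\sigma)$ is perfect, the restriction to $G$ is also onto.
\end{proof}

\subsection{Recovering solutions from a finite image}

From now on $W$ is a finite image of $\Gamma$, and we keep the same names for the images of elements and maps. Let $T=\langle s,t\rangle\le W$. By (R3), $T$ centralises $\iota(K)$. Let $\EE_j$ be the finite set of $T$-conjugates of the parts $e_j(\Lambda')$, and put $\EE=\EE_1\cup\EE_2\cup\EE_3$.

\begin{lemma}\label{grid}
The set $\EE$ is compatible, and $\iota$ is the join of the $T$-conjugates of $p$.
\end{lemma}

\begin{proof}
Any two of $t$, $s$, $st^{-1}$ generate $T$. So, by (R3), a pair of parts taken from different sets $\EE_j$ is $T$-conjugate to a pair $e_j(\Lambda')$, $e_k(\Lambda'')$, and is therefore compatible.

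By (N2),
\begin{equation}\label{copy}
f_2\wedge e_1(\Lambda')=f_2\wedge e_3(\Lambda'),\qquad f_1\wedge e_2(\Lambda')=f_1\wedge e_3(\Lambda').
\end{equation}
In particular $p$ is the meet of any two of $f_1,f_2,f_3$. By Lemma \ref{bool}, $p$ is therefore compatible with every member of $\EE$. Conjugate the two equations in (\ref{copy}) by $s^x$ and $t^x$ respectively, and take the meet with $p$. Using (R3) we obtain
\[
p\wedge e_1(\Lambda')^{s^x}=p\wedge e_3(\Lambda')^{s^x}=p\wedge e_2(\Lambda')^{t^x}.
\]
Thus for $e\in\EE$ we can write $p\wedge e=p\wedge e'$ with $e'$ in whichever set $\EE_j$ we please. Given $f\in\EE$, choose $j$ so that $f$ lies in one of the other two sets. Then $p$, $e'$ and $f$ are pairwise compatible. It follows that $p\wedge e$ is compatible with every $f\in\EE$, and by conjugation so is $p^\tau\wedge e$ for each $\tau\in T$.

The parts $p^\tau$ are pairwise compatible, so we can form $u=\bigvee_{\tau\in T}p^\tau$. This part is fixed by $T$ and is compatible with every member of $\EE$. We claim that $u=\iota$.

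Suppose that $e$ is a part that is fixed by $s$, is compatible with every member of $\EE_1$, and satisfies $e\wedge f_1=0$. Let $e^+$ and $e^-$ be the values of $e_1$ on the sets of edges ending and starting at even vertices. By (R4) and (N1),
\[
(e\wedge e^+)^s=e\wedge e^-=e\wedge\overline{e^+}.
\]
So $s$ interchanges $e\wedge e^+$ and $e\wedge\overline{e^+}$. Since $s$ has odd order, these two parts are equal, and hence $e=0$. This applies to $e=\bar u\wedge f_2$, and shows that $\bar u\wedge f_2=0$. The same argument with $t$, $\EE_2$, $f_2$ in place of $s$, $\EE_1$, $f_1$ now gives $\bar u=0$, proving the claim.

Consequently each $e\in\EE$ is the join of the parts $p^\tau\wedge e$, and so is compatible with every $f\in\EE$. Now apply Lemma \ref{bool}.
\end{proof}

Let $\kappa_\alpha$ $(\alpha\in Y)$ be the atoms of the Boolean algebra generated by $\EE$. They form a splitting of $\iota$. Put $K_\alpha=\kappa_\alpha(K)$, and let $M$ be the central product of these groups. The group $T$ acts on $Y$ by $\kappa_\alpha^\tau=\kappa_{\alpha\tau}$. Each $\kappa_\alpha$ lies below exactly one $\theta_\xi$, and we call $\xi$ the \emph{pattern} at $\alpha$. By Lemma \ref{grid}, each $T$-orbit contains a point $o$ with $\kappa_o\le p$.

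\begin{lemma}\label{torus}
For such a point $o$ there is a solution $\sigma$, of length $n$ say, for which $(x,y)\mapsto os^xt^y$ is a pattern-preserving bijection from $(\Z/n)^2$ to the orbit of $o$.
\end{lemma}

\begin{proof}
For $x\in\Z$, let $\sigma(x)$ be the first entry of the pattern at $os^x$. This is a periodic walk, by (R4). By (R3), the second entry at $os^x$ is initial, so the third entry there is $\sigma(x)$ by (N2). By (R3) again, the first and third entries at $os^xt^y$ are $\sigma(x)$ and $\sigma(x+y)$. Applying (N2) at $ot^y$ shows that the second entry is $\sigma(y)$.

If $\sigma(y)$ is initial, then $y$ is a period of $\sigma$ by (N2). The converse holds because $\sigma(0)$ is initial. The least period $n$ divides the order of $s$, so it is odd. Hence $\sigma$ is a solution of length $n$. Finally, an atom is determined by the patterns at its translates, so $s^xt^y$ fixes $o$ exactly when $n$ divides both $x$ and $y$.
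\end{proof}

Next we pass from the relations, which concern the $\theta_\xi$, to statements about the atoms.

\begin{lemma}\label{supp}
Let $g$ be an element of some $H_i$, an element of $v(B)$, or $\nu(c)$ for a $3$-cycle $c$. Let $D$ be the corresponding support. Then for each $\alpha\in Y$, the element $g$ centralises $\kappa_\alpha(A(F\setminus D))$. It also centralises $\kappa_\alpha(L)$ if $D\cap J=\emptyset$.
\end{lemma}

\begin{proof}
Let $C$ be $A(F\setminus D)$ or $L$, as the case may be. By (R1), the groups $H_i$ with $i\in D\cap F$ centralise $\theta_\xi(C)$. So for $h\in\langle s,t\rangle\le H$, the conjugate $\theta_\xi(C)^h$ is also the conjugate by $\prod_{i\in F\setminus D}h_i$. By (R1), $g$ commutes with this product and with $\theta_\xi(C)$, and hence with $\theta_\xi(C)^h$. Each atom is a meet of parts $\theta_\xi^h$. Since $C$ is perfect, (\ref{meet}) shows that $\kappa_\alpha(C)$ lies in the group generated by the $\theta_\xi(C)^h$.
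\end{proof}

If $\kappa_\alpha\le e$, then $e(k)$ acts on $K_\alpha$ in the same way as $\kappa_\alpha(k)$. As $A(F\setminus D)$ has normal closure $K$, it follows that for the supports $D$ above,
\begin{equation}\label{both}
\hbox{an element centralising $e(K)$ and $\kappa_\alpha(A(F\setminus D))$ centralises $K_\alpha$.}
\end{equation}

\begin{lemma}\label{holo}
The group $H$ permutes the atoms, with the same orbits as $T$. If $h\in H$ fixes $\alpha\in Y$, then $h_i$ centralises $K_\alpha$ for every $i\in F$.
\end{lemma}

\begin{proof}
Let $\kappa_o\le p$. By (R5), Lemma \ref{supp} and (\ref{both}), all the $\delta_i$ and $\rho_i$ centralise $K_o$. So $\delta$ and $\rho$ fix $\kappa_o$. They also normalise $T$, and the first assertion follows.

For the second we may take $\alpha=o$. We may also replace $H$ by its finite image in the direct product of the images of the $H_i$. Let $H_o$ be the stabiliser of $o$, and let $C$ consist of those $h\in H_o$ for which all the $h_i$ centralise $K_o$. Since $H_o$ centralises $K_o$, the subgroup $C$ is normal in $H_o$. It contains $\delta$ and $\rho$. If $\tau\in H_o\cap\langle s,t\rangle$, then $\tau^{-2}=[\tau,\rho^2]\in C$, and so $\tau\in C$ because $\tau$ has odd order. These elements generate $H_o$, so $C=H_o$.
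\end{proof}

\begin{lemma}\label{rel}
Let $X$ be an orbit, with solution $\sigma$. For $\alpha\in X$, each relator of $\sigma$ maps to the centre of $\kappa_\alpha(B)$. Moreover, each element of $v(B)$ is the product of an element of $M$ and an element that centralises $M$, $H^F$ and $\nu(A(F^+))$.
\end{lemma}

\begin{proof}
Let $b\in B$. Write $\ell(\alpha)$ for the label of the first entry of the pattern at $\alpha$, and define $u(\alpha)$ as in the proof of Lemma \ref{onto}.

If $\ell(\alpha)=\#$, then $v(b)\iota(b)^{-1}$ centralises $K_\alpha$, by (R6), Lemma \ref{supp} and (\ref{both}) with $D=I$. So $v(b)$ acts on $K_\alpha$ as $\kappa_\alpha(b)$ does. In general, suppose that $v(b)$ acts on $K_\alpha$ as $\kappa_\alpha(b')$. Conjugating by $s\gamma$ and using (R6), we see that it acts on $K_{\alpha s}$ as $\kappa_{\alpha s}\big((b')^{\ell(\alpha s)}\big)$, where $\#$ is read as $1$. By induction, $v(b)$ acts on each $K_\alpha$ as $\kappa_\alpha(b^{u(\alpha)})$.

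Let $\alpha$ be the position of the $\#$ that follows a relator $R$. Then $v(b)$ acts on $K_\alpha$ both as $\kappa_\alpha(b)$ and as $\kappa_\alpha(b^R)$. So $\kappa_\alpha([b,R])$ is central for all $b\in B$. As $\kappa_\alpha(B)$ is perfect, $\kappa_\alpha(R)$ lies in its centre. By conjugation, the same holds at every point of $X$.

Finally, put $v_0=\prod_{\alpha\in Y}\kappa_\alpha(b^{u(\alpha)})\in M$. Then $g=v_0^{-1}v(b)$ centralises $M$. By (R1) and Lemma \ref{supp}, it also centralises $H_i$ for $i\in F\setminus I$, and $\nu((*\,k\,l))$ for $k,l\in F_0\setminus I$. By (R2), these subgroups and elements generate, together with $M$, a group containing $H^F$ and $\nu(A(F^+))$.
\end{proof}

\subsection{The alternating subgroups}

For an orbit $X$ with solution $\sigma$, identify $\Omega_\sigma$ with a subset $\Omega_X$ of $Y\times F^+$ by Lemma \ref{torus}. Partition it into \emph{fibres} according to the second coordinate. In this subsection, the points of a transversal set or $3$-cycle are required to lie in one set $\Omega_X$ and to have one colour. Call a set or $3$-cycle \emph{vertical} if it lies in $\{\alpha\}\times F$ for some $\alpha$.

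Let $U\subseteq Y$ be the set of points with pattern in $\UU$. The group $H_i$ acts on the fibre $i$, and $A(F^+)$ acts on $U\times F^+$ through the second coordinate.

\begin{lemma}\label{hat}
There are elements $\hat c\in W$, one for each transversal $3$-cycle $c$, with the following properties.
\begin{itemize}
\item[(i)] If $c$ is the vertical copy of $(i\,j\,k)$ above $\alpha$, then $\hat c=\kappa_\alpha((i\,j\,k))$. Also $\hat c^{\,h}=\widehat{c^h}$ for all $c$ and all $h\in H^F$.
\item[(ii)] Conditions {\rm(a)} and {\rm(b)} of Lemma \ref{cycles} hold. Condition {\rm(b)} holds also for $3$-cycles of different colours or in different sets $\Omega_X$.
\item[(iii)] If $c$ moves no point of $\{\alpha\}\times J$, then $\hat c$ centralises $\kappa_\alpha(L)$.
\item[(iv)] The group generated by the elements $\hat c$ contains $\nu(A(F^+))$.
\end{itemize}
\end{lemma}

\begin{proof}
We first treat the $3$-cycles that avoid the fibre $*$. Any transversal set avoiding this fibre can be moved to a vertical one by $H^F$, so we use (i) as the definition of $\hat c$.

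To see that this is consistent, suppose that $h\in H^F$ moves the vertical copy of $(i\,j\,k)$ above $\alpha$ to the copy above $\alpha'$. After multiplying by a diagonal element we may assume that $\alpha=\alpha'$. The coordinates $i,j,k$ of $h$ then centralise $K_\alpha$ by Lemma \ref{holo}, and the other coordinates centralise $\kappa_\alpha((i\,j\,k))$ by Lemma \ref{supp}. This gives (i). Condition (a) follows, for transversal sets of any size at least $5$.

Let $c$ and $c'$ be disjoint. If they share at most one fibre, then one element of $H^F$ makes both of them vertical. Their images then lie in different groups $K_\alpha$, or come from disjoint $3$-cycles of $A(F)$, and in either case they commute. In general, choose points $a,b$ in two further fibres that meet neither $c$ nor $c'$. By (a), $\hat c$ is a word in the elements $\widehat{(\omega\,a\,b)}$ with $\omega$ moved by $c$. Each of these $3$-cycles shares at most one fibre with $c'$. This proves (b).

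For (iii), the same device reduces us to a $3$-cycle with at most one point in $Y\times J$. Such a cycle is made vertical by an element of $\prod_{i\notin J}H_i$, and this group centralises $\kappa_\alpha(L)$ by Lemma \ref{supp}. The resulting $3$-cycle lies either above a point other than $\alpha$, or in $\{\alpha\}\times(F\setminus J)$. In both cases its image centralises $\kappa_\alpha(L)$.

Now let $c$ be any transversal $3$-cycle. Choose distinct $k,l\in F_0$ whose fibres do not meet $c$, and put $\pi=(*\,k\,l)$. Then $c^\pi$ avoids the fibre $*$, and we set
\begin{equation}\label{star}
\hat c=\nu(\pi)\,\widehat{c^\pi}\,\nu(\pi)^{-1}.
\end{equation}
If $c$ itself avoids the fibre $*$, this agrees with the earlier definition, by (R1) and Lemma \ref{supp}.

Suppose that $c$ moves $(\alpha,*)$. To show that (\ref{star}) is independent of $k,l$, it suffices to compare $\pi$ with another choice $\pi'=(*\,k'\,l')$ for which $k,l,k',l'$ are distinct. Write $\pi^{-1}\pi'=\pi_1\pi_2$ with $\pi_2=(k\,k'\,l)$. Then $\pi_1$ fixes $k$, so it is a product of $3$-cycles on $\{*,l,k',l'\}$. Hence $\nu(\pi_1)$ centralises $\widehat{c^\pi}$, by (R1) and Lemma \ref{supp}. By (R2),
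\[
\nu(\pi_2)=\prod_{\alpha'\in U}\kappa_{\alpha'}(\pi_2).
\]
The factors with $\alpha'\ne\alpha$ centralise $\widehat{c^\pi}$ by (b), and the factor with $\alpha'=\alpha$ conjugates it to $\widehat{c^{\pi'}}$ by (a). So (\ref{star}) is well defined.

Each assertion in (i)--(iii) can now be reduced to the case already treated, by conjugating with a single element $\nu((*\,k\,l))$. For (i) we take $h\in H_i$, and choose $k,l\ne i$. For (ii) we choose $k,l$ outside the at most nine fibres concerned. For (iii) we choose $k,l\notin J$, so that $\nu((*\,k\,l))$ centralises $\kappa_\alpha(L)$.

Finally, (\ref{star}) and (R2) show that $\nu((*\,i\,j))$ is the product, over $\alpha\in U$, of the elements attached to the copies of $(*\,i\,j)$ above $\alpha$. Together with (R2) this gives (iv).
\end{proof}

\subsection{Completion of the proof}

Let $X$ be an orbit with base point $o$ and solution $\sigma$, and use the kind assigned to $\sigma$. Applying Lemmas \ref{cycles} and \ref{hat} to each colour gives a homomorphism
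\[
\beta_X:A(\Omega_X)\to W
\]
that restricts to $\kappa_o$ on $A(\{o\}\times F)$. Its image $A_X$ is normalised by $H^F$.

Put $B_o=\kappa_o(B)$. By Lemma \ref{rel} and the validity of the relators, the map $B\to B_o/Z(B_o)$ factors through $S(I)$. Lift the resulting map on $\tQ(I)$ to an epimorphism $\psi:\tQ(I)\to B_o$. The perfect groups $\psi(\tQ(J))$ and $\kappa_o(L)$ agree modulo $Z(B_o)$, so they are equal.

We now apply Lemma \ref{spread}, identifying $I$ with $\{o\}\times I$. Condition (i) of that lemma holds modulo $Z(B_o)$, and therefore holds exactly. Condition (ii) follows from Lemma \ref{hat}(iii), since the transversal $3$-cycles generate $A(\Omega_X\setminus(\{o\}\times J))$. We conclude that the $A_X$-conjugates of $\kappa_o(L)$ generate a quotient $E_X$ of $\tQ(\Omega_X)$, and that $E_X$ contains $B_o$. In particular $E_X$ contains $\kappa_o(A(I))$, whose normal closure in $A_X$ is $A_X$. Thus
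\[
E_X=\langle A_X,\kappa_o(L)\rangle.
\]

Given $i\in F$, choose $\pi\in A(F)$ with $i\pi\notin J$. By (R2) and Lemma \ref{supp}, $H_i$ centralises $\kappa_o(L^{\pi^{-1}})$. This group generates $E_X$ together with $A_X$, so $H_i$ normalises $E_X$. It follows that $E_X$ contains $K_\alpha$ for every $\alpha\in X$.

By Lemma \ref{hat}(ii) and (iii), the groups $E_X$ for different orbits commute. Their product $E$ contains $M$, and it contains $\nu(A(F^+))$ by Lemma \ref{hat}(iv). It is normalised by $H^F$. It is also contained in $\langle M,H^F,\nu(A(F^+))\rangle$, so Lemma \ref{rel} shows that it is normalised by $v(B)$. Hence $E$ is normal in $W$.

In $W/E$ the homomorphism $\iota$ is trivial. By (R7), the perfect group $v(B)$ then has abelian, and so trivial, image. By (R2), the commuting groups $H_i$ of a given colour have the same image, which is therefore abelian. So $W/E$ is abelian, and since $E$ is perfect we have $W'=E$.

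As $G=\Gamma'$ has finite index in $\Gamma$, every finite image of $G$ is an image of $W'$ for some finite image $W$ of $\Gamma$. It is therefore a central product of quasisimple groups, each with simple quotient $S(\Omega_\sigma)$ for some solution $\sigma$. Together with Lemma \ref{onto}, this proves Theorem \ref{ingr}. \qed

\section{Proofs of the corollaries}

\noindent{\bf Proof of Corollary \ref{spec}. }
Clearly (iii) implies (ii), and (ii) implies (i) by Theorem \ref{upper}. Suppose that $\NN$ is recognised in nondeterministic time $O(n^c)$, and choose $k>c/\epsilon$. Integer $k$th roots can be extracted in time polynomial in the number of digits. So $\{S_{n^k}:n\in\NN\}$ satisfies the hypotheses of Theorem \ref{main}, and (iii) follows. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{fields}. }
A set of the stated form is recursively enumerable, since the finite images of $G$ can be listed. Conversely, fix a machine enumerating a given set of prime powers. Let $\FF$ consist of the groups $\PSL_d(q)$ such that $d\ge10$, $q\le d$, and $q$ is enumerated within $\log_2d$ steps. Theorem \ref{main} applies to $\FF$ and gives the required group. \qed

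\medskip
\noindent{\bf Proof of Corollary \ref{hard}. }
For (i), the problem lies in NEXP by Theorem \ref{upper}. By padding, NE contains a NEXP-complete set $\NN$. Take $G$ and $k$ as in Corollary \ref{spec}(ii). Then $n\mapsto n^k$ is a polynomial-time reduction of $\NN$ to our problem.

For (ii), both properties are clearly $\Pi^0_2$. It is $\Pi^0_2$-complete to decide whether a given machine enumerates an infinite set. Given such a machine, let $\FF$ consist of the groups $A_n$ for which a new element is enumerated at step $\lfloor\log_2n\rfloor$. This set satisfies the hypotheses of Theorem \ref{main}, and it is infinite exactly when the enumerated set is. Omitting the final direct product, the construction of Section \ref{deduc} computes from the machine a presentation of a group whose simple images are all but finitely many of the members of $\FF$. This is the required reduction. \qed

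\begin{thebibliography}{99}

\bibitem{BGKLP} L. Babai, A.J. Goodman, W.M. Kantor, E.M. Luks and P.P. P\'alfy, Short presentations for finite groups, \emph{J. Algebra} {\bf 194} (1997), 79--112.

\bibitem{BS} L. Babai and E. Szemer\'edi, On the complexity of matrix group problems I, \emph{Proc. 25th IEEE Symposium on Foundations of Computer Science} (1984), 229--240.

\bibitem{Ba} G. Baumslag, A finitely presented metabelian group with a free abelian derived group of infinite rank, \emph{Proc. Amer. Math. Soc.} {\bf 35} (1972), 61--62.

\bibitem{BGT} E. Breuillard, B. Green and T. Tao, Approximate subgroups of linear groups, \emph{Geom. Funct. Anal.} {\bf 21} (2011), 774--819.

\bibitem{BELS} M.R. Bridson, D.M. Evans, M.W. Liebeck and D. Segal, Algorithms determining finite simple images of finitely presented groups, \emph{Invent. Math.} {\bf 218} (2019), 623--648; arXiv:1710.07183.

\bibitem{BW} M.R. Bridson and H. Wilton, The triviality problem for profinite completions, \emph{Invent. Math.} {\bf 202} (2015), 839--874.

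\bibitem{CM} H.S.M. Coxeter and W.O.J. Moser, \emph{Generators and relations for discrete groups}, 4th ed., Springer, 1980.

\bibitem{FYZZ} H. Fu, N. Yu, X. Zhang and T. Zhao, LIN-MIP$^*$ = RE, arXiv:2612.47621.

\bibitem{GLS} D. Gorenstein, R. Lyons and R. Solomon, \emph{The classification of the finite simple groups, Number 3}, Amer. Math. Soc., 1998.

\bibitem{GKKL} R.M. Guralnick, W.M. Kantor, M. Kassabov and A. Lubotzky, Presentations of finite simple groups: a quantitative approach, \emph{J. Amer. Math. Soc.} {\bf 21} (2008), 711--774.

\bibitem{JS} N.D. Jones and A.L. Selman, Turing machines and the spectra of first-order formulas, \emph{J. Symbolic Logic} {\bf 39} (1974), 139--150.

\bibitem{KN} M. Kassabov and N. Nikolov, Cartesian products as profinite completions, \emph{Int. Math. Res. Not.} (2006); arXiv:math/0602446.

\bibitem{KM} S. Krsti\'c and J. McCool, Presenting $\mathrm{GL}_n(k\langle T\rangle)$, \emph{J. Pure Appl. Algebra} {\bf 141} (1999), 175--183.

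\bibitem{LS} M.W. Liebeck and A. Shalev, Residual properties of free products of finite groups, \emph{J. Algebra} {\bf 268} (2003), 286--289.

\bibitem{Ne} V. Nekrashevych, Simple groups of dynamical origin, \emph{Ergodic Theory Dynam. Systems} {\bf 39} (2019), 707--732.

\bibitem{OAI} OpenAI, An infinite finitely presented simple amenable group, preprint (2026), github.com/openai/math.

\bibitem{Py} L. Pyber, Groups of intermediate subgroup growth and a problem of Grothendieck, \emph{Duke Math. J.} {\bf 121} (2004), 169--188.

\bibitem{PS} L. Pyber and E. Szab\'o, Growth in finite simple groups of Lie type, \emph{J. Amer. Math. Soc.} {\bf 29} (2016), 95--146.

\bibitem{Ro} R.M. Robinson, Undecidability and nonperiodicity for tilings of the plane, \emph{Invent. Math.} {\bf 12} (1971), 177--209.

\bibitem{Se} D. Segal, The finite images of finitely generated groups, \emph{Proc. London Math. Soc.} {\bf 82} (2001), 597--613.

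\bibitem{Sl} A.M. Slobodskoi, Undecidability of the universal theory of finite groups, \emph{Algebra and Logic} {\bf 20} (1981), 139--156.

\bibitem{TW} M.C. Tamburini and J.S. Wilson, A residual property of certain free products, \emph{Math. Z.} {\bf 186} (1984), 525--530.

\end{thebibliography}

\end{document}
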